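\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\CT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Ho}{\operatorname{H}}

\begin{document}

\title[Mixing Reeb Flows with Finitely Many Closed Orbits]{On Topologically Mixing Reeb Flows with Finitely Many Closed Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Reeb flow with finitely many closed orbits can be topologically mixing. On every prequantization circle bundle of dimension $2n-1\geq 7$ over a toric base $B$, we construct a contact form of class $C^{n-2}$ whose Reeb flow is topologically mixing and has exactly $\dim\Ho_*(B;\Q)$ simple closed orbits, all non-degenerate. In particular, there are strictly convex hypersurfaces in $\R^{2n}$ with exactly $n$ closed characteristics and a topologically mixing Reeb flow. We also construct topologically mixing Hamiltonian pseudo-rotations of complex projective spaces. These systems have Diophantine rotation numbers and are not $C^0$-rigid. Their smoothness is finite and grows linearly with the dimension; the $C^\infty$ case is left open.
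\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper is about the dynamics of Reeb flows with finitely many closed orbits on prequantization $S^1$-bundles. We prove that such a flow can be topologically mixing. The examples live on every prequantization bundle of dimension $2n-1\geq 7$ with toric base, for instance on the standard contact sphere, and the contact form is of class $C^{n-2}$. The number of closed orbits equals the total Betti number of the base. The same method produces topologically mixing Hamiltonian diffeomorphisms of $\CP^{n-1}$ with exactly $n$ periodic points. The precise statements are Theorems \ref{thm:main} and \ref{thm:ham}.

Reeb dynamics on a prequantization bundle depends strongly on the base. For a symplectically aspherical base, the contact Conley conjecture predicts infinitely many simple closed orbits. Under additional hypotheses, this was proved by Ginzburg, G\"urel and Macarini \cite{GGM} using contact homology, and by Ginzburg and Shon \cite{GS} using a linking number filtration on symplectic homology. For a toric base the conjecture fails, as irrational ellipsoids show. Systems with finitely many closed orbits are called \emph{pseudo-rotations}, and the basic question about them is how closely they must resemble a rotation. Much is now known about their periodic orbits; see \cite{AM,CGG24,CGG26}. Here we are concerned with the other orbits.

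Since Katok's work \cite{Ka}, based on the method of \cite{AK}, it has been known that a pseudo-rotation can be ergodic; see also \cite{FK,LRS}. However, that method naturally yields \emph{rigid} systems: some sequence of iterates converges to the identity. This excludes mixing in any sense, and whether a pseudo-rotation can be mixing is a long-standing question; see \cite{AFLXZ,FK}. The known results are all negative. They are due to Bramham \cite{Br} and to Avila, Fayad, Le~Calvez, Xu and Zhang \cite{AFLXZ} in dimension two, and to Ginzburg and G\"urel \cite{GG} for complex projective spaces.

Our examples give a positive answer, for topological mixing, in any prescribed finite smoothness once the dimension is large enough. We do not obtain $C^\infty$ examples, we say nothing about contact manifolds of dimension three or five, and we do not claim mixing with respect to the volume.

The idea is to make the whole flow mix through a thin invariant set. Slowing down an irrational linear flow on a torus until it stops somewhere produces a topologically mixing flow; such flows go back to Stepanoff \cite{St} and Oxtoby \cite{Ox}. If a system has a sequence of invariant tori of this kind which become dense, then it is topologically mixing. The difficulty is to insert such a torus into a Reeb flow without creating closed orbits. Cutting off the perturbation in the usual way changes the frequencies on nearby tori, and resonances then appear. We avoid this by solving a Hamilton--Jacobi equation with a singularity, so that every nearby torus survives with \emph{exactly} its original frequency. The new flow is smoothly conjugate to the old one off a single torus, and hence the construction can be repeated.

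The paper is organized as follows. Section \ref{sec:prelim} fixes the notation and collects the arithmetic facts we need. In Section \ref{sec:model}, we build the local model and prove that it is topologically mixing on the singular torus. In Section \ref{sec:pert}, we show that arbitrarily small perturbations suffice, first to pass an invariant torus through two given open sets and then to make it mixing. The main theorems are stated, compared with earlier work and proved in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions}
Throughout the paper, $n\geq 4$ and
$$
m=n-2\geq 2.
$$
We set $\T^n=\R^n/\Z^n$ and identify both its Lie algebra and the dual space with $\R^n$. The Hamilton equations are $\dot q=\p_pH$, $\dot p=-\p_qH$. We write $A\lesssim B$ or $A=O(B)$ when $|A|\leq CB$ with a constant $C$ independent of the point and of the small parameter under discussion.

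A flow or a map $\varphi^t$ is \emph{topologically mixing} if for any non-empty open sets $U$ and $V$ we have $\varphi^t(U)\cap V\neq\emptyset$ for all large $t$. (For a map, $t$ is an integer.) It is \emph{$C^0$-rigid} if $\varphi^{t_i}$ converges uniformly to the identity for some sequence $t_i\to\infty$. On a manifold of positive dimension the two properties are incompatible.

\subsection{Toric prequantization bundles}
\label{sec:toric}
Let $B$ be a closed connected symplectic toric manifold of dimension $2n-2$ with integral symplectic form. Let $M\to B$ be its prequantization bundle, with contact structure $\xi$, and let $X$ be the symplectization of $M$. Thus $M$ is the quotient of $X$ by dilations. A function on $X$ is called \emph{homogeneous} if it is homogeneous of degree one, and a map if it commutes with dilations.

Contact forms supporting $\xi$ correspond to positive homogeneous functions $H$: the form is the restriction of the Liouville form to $\{H=1\}\cong M$. Its Reeb flow is the flow induced on $M$ by the Hamiltonian flow of $H$. We call it the Reeb flow of $H$.

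The torus action on $B$ and the structure group of the bundle combine into an action of $\T^n$ on $X$. This action has a homogeneous moment map $p\colon X\to\R^n$, whose image is the cone $C$ over the moment polytope of $B$, with the vertex removed. Let $C^\circ$ be the interior of $C$. The open dense set $X^\circ=p^{-1}(C^\circ)$ can be identified with $\T^n\times C^\circ$ so that the Liouville form becomes $p\cdot dq$; see \cite{Le}. For a ray $\rho\subset C^\circ$, we set $X_\rho=\T^n\times\rho$ and denote by $T_\rho$ its image in $M$, which is an $n$-torus. A \emph{compact cone} is a subcone of $C^\circ$ whose set of rays is compact.

Fix a vector $\omega\in\R^n$ which is positive on $C$, and set
$$
H_0=\omega\cdot p .
$$
Denote the corresponding contact form by $\alpha_\omega$. For a homogeneous function, $\|\cdot\|$ stands for the $C^m$-norm of its restriction to $\{H_0=1\}$.

Assume that the components of $\omega$ are linearly independent over $\Q$. Then the simple closed orbits of $\alpha_\omega$ are the one-dimensional orbits of $\T^n$, i.e., the fibers over the fixed points in $B$. There are $\dim\Ho_*(B;\Q)$ of them. The rotation numbers of such an orbit are ratios of the components of $\omega$ in a suitable basis of $\Z^n$. Hence the orbit and all its iterates are non-degenerate.

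\subsection{Frequency vectors}
We say that $\omega$ is of \emph{algebraic type} if its components $\omega_1,\ldots,\omega_n$ form a $\Q$-basis of a totally real number field $\K\subset\R$. Such vectors are dense in $\R^n$, because the class is invariant under $\operatorname{GL}(n,\Q)$. From now on, $\omega$ is of algebraic type.

We use this assumption in two ways. First, by Schmidt's theorem \cite{Sc}, a vector $\nu\in\R^m$ whose components are algebraic and linearly independent over $\Q$ satisfies $|k\cdot\nu|\geq c_\tau|k|^{-\tau}$ for all non-zero $k\in\Z^m$, for every $\tau>m-1$. In particular, for $\nu=(\omega_1,\ldots,\omega_m)$ there is $c>0$ with
\begin{equation}
\label{eq:dioph}
|k\cdot\nu|\geq c\,|k|^{-(m-3/4)},\qquad k\in\Z^m\setminus\{0\}.
\end{equation}
Second, $\omega$ is self-similar in the following sense, familiar from the renormalization of invariant tori; cf.\ \cite{Ko}.

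\begin{Lemma}
\label{lemma:bases}
There are non-zero algebraic numbers $c_1,\ldots,c_n$ and a sequence $\ell\to 0$ with the following property. For each $\ell$ in the sequence, $\Z^n$ has a basis $a_1,\ldots,a_n$, with dual basis $b_1,\ldots,b_n$, such that
\begin{equation}
\label{eq:bases}
b_i\cdot\omega=\eps\,\omega_i,\qquad b_i=O(\ell^{-1}),\qquad
a_i=\eps^{-1}c_i\,\omega+O(\ell),
\end{equation}
where $\eps=\ell^{\,n-1}$.
\end{Lemma}

\begin{proof}
The units of $\K$ preserving the module $\Z\omega_1+\ldots+\Z\omega_n$ have finite index in the unit group. By Dirichlet's theorem, their logarithmic image is a full lattice in the trace-zero hyperplane. Hence there is a sequence of such units $\eta\to+\infty$ whose other $n-1$ conjugates have absolute values comparable to $\eta^{-1/(n-1)}$. Set $\eps=1/\eta$ and $\ell=\eps^{1/(n-1)}$.

Let $A\in\operatorname{GL}(n,\Z)$ be the matrix with $A\omega=\eta\,\omega$. The Galois conjugates of $\omega$ form an eigenbasis of $A$ independent of $\eta$, and the eigenvalues are the conjugates of $\eta$. Let $a_i$ be the columns of $A$ and $b_i$ the rows of $A^{-1}$. Let $c_i$ be the coefficient of $\omega$ in the expansion of the $i$th standard basis vector in this eigenbasis. Then $c_i$ is algebraic and \eqref{eq:bases} holds. Finally, $c_i\neq 0$, since the non-zero integer vector $a_i$ cannot be $O(\ell)$.
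\end{proof}

\section{Slowing down a linear flow}
\label{sec:model}

\subsection{The local model}
Consider the space $\Omega=\T^m\times\R^m\times\R$ with coordinates $(\theta,u,z)$. Here $u$ is the momentum conjugate to $\theta$, and $z$ is a parameter. Let $\Omega^*$ be the complement of the torus $\T^m\times\{(0,0)\}$. Fix a vector $\nu$ satisfying \eqref{eq:dioph}.

\begin{Proposition}
\label{prop:model}
There exist functions $F\in C^m(\Omega)$, $S\in C^\infty(\Omega^*)$ and $f\in C^1(\T^m)$, where $f(0)=0$ and $f>0$ elsewhere, such that
\begin{itemize}
\item[\rm{(i)}] $F=\nu\cdot u$ and $S=0$ outside a compact subset of $\Omega$;
\item[\rm{(ii)}] the map $\CT(\theta,u,z)=(\theta,u+\p_\theta S,z)$ is a diffeomorphism of $\Omega^*$, and $F\circ\CT=\nu\cdot u$;
\item[\rm{(iii)}] $F=f(\theta)\,\nu\cdot u$ near every point $(\theta,0,0)$ with $\theta\neq 0$.
\end{itemize}
\end{Proposition}

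Assertion (ii) is the Hamilton--Jacobi equation. It says that $\Omega^*$ is foliated by invariant tori of $F$, all with frequency $\nu$. By (iii), the flow on the remaining torus is $\dot\theta=f(\theta)\nu$, which stops at $\theta=0$. The two facts are compatible because $1/f$ will be integrable with mean one. On the nearby tori we replace $1/f$ by smooth densities with the same mean.

\begin{proof}
Set
$$
\gamma=m-\tfrac12,\qquad \beta=\gamma+1,\qquad \delta_0=\tfrac14 .
$$

{\bf Step 1: Densities.} Choose a smooth positive non-increasing function $\phi$ on $[0,\infty)$ which is constant near $0$, is equal to $t^{-\gamma}$ for $t\geq 1$, and satisfies
\begin{equation}
\label{eq:mass}
\int_0^1\phi(t)\,t^{m-1}\,dt=\int_0^1 t^{-\gamma}\,t^{m-1}\,dt .
\end{equation}
The right-hand side is finite since $\gamma<m$. To find $\phi$, start with a function $\phi\leq t^{-\gamma}$ meeting all requirements except \eqref{eq:mass}. Then add a suitable multiple of a non-increasing bump function which is constant near $0$ and supported in $[0,1)$.

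For $0<\delta\leq\delta_0$, set $\psi_\delta(\theta)=\delta^{-\gamma}\phi(|\theta|/\delta)$ on $\R^m$. Thus $\psi_\delta=|\theta|^{-\gamma}$ for $|\theta|\geq\delta$. By \eqref{eq:mass}, the difference $\psi_\delta-\psi_{\delta_0}$ has zero integral. It is supported in the ball $|\theta|\leq\delta_0$, and we regard it as a function on $\T^m$. For $j\geq1$,
\begin{equation}
\label{eq:bumps}
(\delta\p_\delta)^j\psi_\delta(\theta)=\delta^{-\gamma}g_j(\theta/\delta),
\end{equation}
where $g_j$ is smooth, is supported in the unit ball and has zero integral.

Let $\kappa>0$ be a small constant, to be fixed in Step 3, with $\kappa\psi_{\delta_0}\leq 1/2$. Set
$$
W_\delta=1+\kappa(\psi_\delta-\psi_{\delta_0}).
$$
Then $W_\delta\geq 1/2+\kappa\psi_\delta$ on the ball $|\theta|\leq\delta_0$, and $W_\delta=1$ outside it. Since $\phi'\leq 0$, we have $\delta\p_\delta\psi_\delta\geq-\gamma\psi_\delta$. Also $|\delta\p_\delta\psi_\delta|\lesssim\psi_\delta$ by \eqref{eq:bumps}. Hence
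\begin{equation}
\label{eq:W}
\delta\p_\delta W_\delta\geq-\gamma W_\delta,\qquad
|\delta\p_\delta W_\delta|\lesssim W_\delta,\qquad
W_\delta\lesssim\delta^{-\gamma},
\end{equation}
with constants independent of $\kappa$.

For $\theta\neq0$, the value $W_\delta(\theta)$ does not depend on $\delta$ as long as $\delta\leq|\theta|$. Denote its reciprocal by $f(\theta)$, and set $f(0)=0$. The function $f$ is smooth and positive away from $0$. Near $0$ it has the form $|\theta|^\gamma/(\kappa+\mathrm{const}\cdot|\theta|^\gamma)$. Therefore
\begin{equation}
\label{eq:f}
|D^jf|\lesssim|\theta|^{\gamma-j}\qquad\text{for all } j\geq0,
\end{equation}
and $f\in C^1$ because $\gamma\geq 3/2$.

{\bf Step 2: The cohomological equation.} Set $L=\nu\cdot\p_\theta$, and let $\sigma_\delta$ be the zero-mean solution of $L\sigma_\delta=\psi_\delta-\psi_{\delta_0}$ on $\T^m$. By \eqref{eq:dioph}, it exists and is smooth in $(\theta,\delta)$. We claim that for all $j\geq 0$ and all multi-indices $I$,
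\begin{equation}
\label{eq:sigma}
\big|\p_\theta^I(\delta\p_\delta)^j\sigma_\delta\big|\lesssim\delta^{1/2-\gamma-|I|}.
\end{equation}

We use the standard spacing argument for small divisors; cf.\ \cite{Ru}. For $R\geq1$, there are $O(R^m)$ numbers $k\cdot\nu$ with $|k|\leq R$. One of them is $0$, and by \eqref{eq:dioph} they are separated by at least $c(2R)^{-(m-3/4)}$. Hence
$$
\sum_{0<|k|\leq R}\frac1{|k\cdot\nu|}\lesssim R^{m-3/4}\log(2R)\lesssim R^{m-1/2}.
$$
Now let $g$ be a smooth function with zero integral, supported in the unit ball. The Fourier coefficients of $g(\theta/\delta)$ are $O\big(\delta^m(1+\delta|k|)^{-m}\big)$. Summing over dyadic shells, we see that the zero-mean solution of $L\sigma=g(\theta/\delta)$ satisfies
$$
|\sigma|\lesssim\delta^m\sum_{i\geq0}2^{-im}\big(2^i/\delta\big)^{m-1/2}\lesssim\delta^{1/2}.
$$
Applying this to $g=\p^Ig_j$ and using \eqref{eq:bumps}, we obtain \eqref{eq:sigma} for $j\geq1$. The case $j=0$ follows by integrating the case $j=1$ from $\delta$ to $\delta_0$, since $\sigma_{\delta_0}=0$ and the exponent in \eqref{eq:sigma} is negative.

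{\bf Step 3: The generating function.} Since $\nu_1\neq0$, we can use $\nu\cdot u$ and $(u_2,\ldots,u_m)$ as coordinates in place of $u$. We denote them by $(h,Y)$ on the source of $\CT$ and by $(E,y)$ on the target. We write $\nabla'=(\p_{\theta_2},\ldots,\p_{\theta_m})$.

For $(h,Y,z)\neq0$, let $N=N(h,Y,z)$ be the unique positive solution of
$$
\frac{h^2}{N^{2\beta}}+\frac{|Y|^2+z^2}{N}=1 .
$$
The function $N$ is smooth, and $N(t^\beta h,t^{1/2}Y,t^{1/2}z)=tN(h,Y,z)$. Differentiating the equation gives $0\leq\beta h\,\p_hN\leq N$. Choose a smooth concave non-decreasing function $\chi$ with $\chi(t)=t$ near $0$ and $\chi(t)=\delta_0$ for $t\geq2\delta_0$. From now on,
$$
\delta=\chi(N),
$$
and we extend $\delta$ continuously by $0$ at the origin. In the region $N\leq2\delta_0$ we have
\begin{equation}
\label{eq:delta}
0\leq\beta h\,\p_h\delta\leq\delta,\qquad
|h|\lesssim\delta^\beta,\qquad |\p_Y\delta|\lesssim\delta^{1/2}.
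\end{equation}

Set
$$
S=\kappa\,h\,\sigma_\delta(\theta).
$$
This function vanishes for $N\geq2\delta_0$. The map $\CT$ preserves $\theta$ and $z$, and is given by
\begin{equation}
\label{eq:T}
E=h+LS=h\,W_\delta(\theta),\qquad y=Y+\kappa\,h\,\nabla'\sigma_\delta(\theta).
\end{equation}
By \eqref{eq:W} and \eqref{eq:delta},
$$
\p_hE=W_\delta+\frac{h\,\p_h\delta}{\delta}\,\delta\p_\delta W_\delta
\geq\Big(1-\frac\gamma\beta\Big)W_\delta=\frac{W_\delta}{\beta}.
$$
Using in addition \eqref{eq:sigma}, we find
$$
|\p_YE|\lesssim\delta^{\beta-1/2}\,W_\delta,\qquad
|\p_hy|\lesssim\kappa\,\delta^{1/2-\beta},\qquad
|\p_Yy-\mathrm{Id}|\lesssim\kappa,
$$
with constants independent of $\kappa$. Thus the Jacobian of $\CT$ is
$$
\p_hE\cdot\det\Big(\p_Yy-\frac{\p_hy\,\p_YE}{\p_hE}\Big)=\p_hE\cdot\big(1+O(\kappa)\big).
$$
We now fix $\kappa$ so small that everywhere on $\Omega^*$
\begin{equation}
\label{eq:jac}
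\det D\CT\geq\frac{W_\delta}{2\beta}>0 .
\end{equation}

As $\delta\to0$, we have $|E|\lesssim\delta$ and $|y-Y|\lesssim\delta^{1/2}$. Hence $\CT$ extends continuously to $\Omega$ by the identity on $\Omega\setminus\Omega^*$. The extension is the identity outside a compact set. Furthermore, $E=0$ implies that $h=0$ and $y=Y$, so $\CT(\Omega^*)\subset\Omega^*$. It follows that $\CT\colon\Omega^*\to\Omega^*$ is a proper local diffeomorphism of a connected manifold, and thus a covering. A point far enough from the origin has only one preimage. Therefore, $\CT$ is a diffeomorphism of $\Omega^*$ and a homeomorphism of $\Omega$.

Set $F=h\circ\CT^{-1}$. Then (i) and (ii) hold. Let us view $\delta$ as a continuous function on the target by composing it with $\CT^{-1}$. On the open set $\{|\theta|>\delta\}$, equation \eqref{eq:T} reads $E=h/f(\theta)$. In other words,
\begin{equation}
\label{eq:outer}
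F=f(\theta)E\qquad\text{when }|\theta|>\delta .
\end{equation}
This proves (iii). It also shows that $F$ is smooth away from the single point $(\theta,u,z)=0$.

{\bf Step 4: Regularity.} We claim that near this point
\begin{equation}
\label{eq:symbol}
|D^jF|\lesssim\max(|\theta|,\delta)^{\beta-j}\qquad\text{for all }j\geq0 .
\end{equation}
Since $\beta>m$, all derivatives of order at most $m$ then tend to zero at the point, and hence $F\in C^m$.

If $|\theta|>\delta$, then $|E|=|h|/f\lesssim\delta^\beta|\theta|^{-\gamma}\leq|\theta|$. In this case \eqref{eq:symbol} follows from \eqref{eq:f} and \eqref{eq:outer}.

Now consider a point with $|\theta|\leq\delta$. Let $d$ be the value of $\delta$ there; it is small, so $\delta=N$ nearby. Rescale the variables by
$$
\theta=d\,\tilde\theta,\qquad h=d^\beta\tilde h,\qquad E=d\,\tilde E,\qquad
(Y,y,z)=d^{1/2}(\tilde Y,\tilde y,\tilde z),
$$
and write $\tilde N=N(\tilde h,\tilde Y,\tilde z)$. Then \eqref{eq:T} becomes
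\begin{align*}
\tilde E&=\tilde h\,\Big(\kappa\,\psi_{\tilde N}(\tilde\theta)+d^\gamma\big(1-\kappa\psi_{\delta_0}(d\tilde\theta)\big)\Big),\\
\tilde y&=\tilde Y+\kappa\,\tilde h\,d^{\gamma+1/2}\,\big(\nabla'\sigma_{d\tilde N}\big)(d\tilde\theta).
\end{align*}
On the set where $|\tilde\theta|\leq2$ and $1/2\leq\tilde N\leq2$, all derivatives of the right-hand sides are bounded uniformly in $d$. For the second line this is \eqref{eq:sigma}. By \eqref{eq:jac}, the Jacobian of the rescaled map at our point is at least $d^\gamma W_d/2\beta\geq\kappa\phi(1)/2\beta$. Thus all derivatives of $\tilde h$ as a function of $(\tilde\theta,\tilde E,\tilde y,\tilde z)$ are bounded at the point, uniformly in $d$. Scaling back gives $|D^jF|\lesssim d^{\beta-j}$, which completes the proof.
\end{proof}

\subsection{Mixing on the singular torus}
The next lemma is a version of the classical fact that Stepanoff flows are topologically mixing; cf.\ \cite{Ox,St}. The function $f$ is the one from Proposition \ref{prop:model}.

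\begin{Lemma}
\label{lemma:stepanoff}
Let $T$ be a torus and $\theta\colon T\to\T^m$ a homomorphism. Let $v$ be a vector generating a dense one-parameter subgroup of $T$, such that $\theta_*v$ is a positive multiple of $\nu$. Denote by $\psi^t$ the flow of $\dot q=f(\theta(q))\,v$. Then for any non-empty open sets $U,V\subset T$ there is $t_0$ such that
$$
\psi^t(U)\cap(V+x)\neq\emptyset\qquad\text{for all }t\geq t_0\text{ and all }x\in T .
$$
\end{Lemma}

\begin{proof}
By compactness, there are finitely many non-empty open sets such that every translate of $V$ contains one of them. Hence it suffices to treat $x=0$.

Choose $s_-<0<s_+$ with $s_-v\in U$ and $s_+v\in V$. The homomorphism $\theta$ is onto, because its image contains a dense line. Since $m\geq2$, there is a vector $e$ with $\theta_*e$ not parallel to $\nu$. The line $s\mapsto\theta(sv)$ is injective. Therefore, for small $r>0$ the segment
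$$
\{sv+re\mid s_-\leq s\leq s_+\}
$$
avoids $\ker\theta$, begins in $U$ and ends in $V$. This segment is a trajectory of $\psi^t$, traversed in time
$$
t(r)=\int_{s_-}^{s_+}\frac{ds}{f\big(\theta(sv+re)\big)} .
$$
The function $t(r)$ is continuous. Since $f$ is Lipschitz and $f(0)=0$, Fatou's lemma shows that $t(r)\to\infty$ as $r\to0$. Thus $t(r)$ takes all sufficiently large values.
\end{proof}

\section{Two small perturbations}
\label{sec:pert}

We return to the setting of Section \ref{sec:toric}, with $\omega$ of algebraic type.

\subsection{Passing a torus through two open sets}
The first perturbation is a single step of the Anosov--Katok type \cite{AK,Ka}. The frequency $\omega$ is not changed, and the smallness comes from a good rational approximation.

\begin{Proposition}
\label{prop:connect}
Let $\Lambda$ be a finite set of rays in $C^\circ$, and let $U,V\subset X$ be non-empty open sets invariant under dilations. Then there exist a compact cone $D$ disjoint from $\Lambda$ and a sequence of homogeneous symplectomorphisms $\Theta$ of $X$, equal to the identity outside $\T^n\times D$, such that
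\begin{itemize}
\item[\rm{(i)}] $\|H_0\circ\Theta-H_0\|\to0$;
\item[\rm{(ii)}] for each $\Theta$, the rays $\rho$ for which $X_\rho$ meets both $\Theta(U)$ and $\Theta(V)$ form a non-empty open set.
\end{itemize}
\end{Proposition}

\begin{proof}
Choose non-empty open sets $A_1\times O_1\subset U$ and $A_2\times O_2\subset V$, where $A_i\subset\T^n$ and $O_i\subset C^\circ$ are cones. Pick distinct points $P_i\in O_i$ in the hyperplane $\omega\cdot p=1$ such that the segment $[P_1,P_2]$ avoids $\Lambda$. Write $P_2-P_1=\varrho\,e$ with $|e|=1$ and $\varrho>0$. Then $\omega\cdot e=0$.

Let $\chi$ be a smooth homogeneous function on $C^\circ$ which is equal to $\omega\cdot p$ near the segment and is supported in a compact cone $D$ disjoint from $\Lambda$. Let $g\colon\R/\Z\to\R$ be a smooth function with
$$
g(0)=0,\qquad g'(0)=-\varrho,\qquad g(1/2)=g'(1/2)=0 .
$$

Take the bases from Lemma \ref{lemma:bases}. Expand the vector $\ell^{-1}\log(1/\ell)\,e$ in the basis $b_1,\ldots,b_n$ and round the coefficients to integers. This gives a vector $k\in\Z^n$. By \eqref{eq:bases} and the identity $\omega\cdot e=0$,
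\begin{equation}
\label{eq:k}
k=\ell^{-1}\log(1/\ell)\,e+O(\ell^{-1}),\qquad \omega\cdot k=O(\ell^{\,n-1}).
\end{equation}
In particular, $\hat k=k/|k|\to e$ as $\ell\to0$.

Let $\Theta$ be the time-one map of the homogeneous Hamiltonian $|k|^{-1}g(k\cdot q)\,\chi(p)$. In terms of $x=k\cdot q\in\R/\Z$, its flow satisfies the closed system
$$
\dot x=g(x)\,\hat k\cdot\nabla\chi(p),\qquad \dot p=-g'(x)\,\chi(p)\,\hat k .
$$
This system depends on $k$ only through $\hat k$. Hence
$$
p\circ\Theta=p+\Delta(k\cdot q,p,\hat k)\,\hat k,
$$
where $\Delta$ is a fixed smooth function on $\R/\Z\times C^\circ\times S^{n-1}$, vanishing for $p\notin D$. By \eqref{eq:k},
$$
\|H_0\circ\Theta-H_0\|\lesssim|\omega\cdot\hat k|\,|k|^m
\lesssim\ell^{\,n-1}\big(\ell^{-1}\log(1/\ell)\big)^{m-1}\to0 .
$$
This proves (i).

For small $\ell$, there are points $q_1\in A_1$ with $k\cdot q_1=0$ and $q_2\in A_2$ with $k\cdot q_2=1/2$. The map $\Theta$ fixes $\{q_2\}\times O_2$ pointwise. Along the trajectory of $(q_1,P_1)$, we have $x=0$ and $\dot p=\varrho\,\chi(p)\,\hat k$. As $\hat k\to e$, the endpoint of this trajectory has momentum converging to $P_2$, and hence lying in $O_2$. So some $X_\rho$ meets both $\Theta(U)$ and $\Theta(V)$. The set of such rays is open, and (ii) follows after discarding finitely many terms of the sequence.
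\end{proof}

\subsection{Making a torus mixing}
The model of Proposition \ref{prop:model} is not a small perturbation of a linear flow, and its stop point is a fixed point. We deal with both issues by placing it on an $m$-dimensional quotient of $\T^n$ on which the linear flow is very slow. The stop point then lifts to a two-torus carrying an irrational flow. This is the reason for taking $m=n-2$.

\begin{Proposition}
\label{prop:insert}
Let $O\subset C^\circ$ be a non-empty open cone. Then there exist a compact cone $D\subset O$, a ray $\rho\subset D$ and a sequence of homogeneous $C^m$-functions $K$ on $X$, equal to $H_0$ outside $\T^n\times D$, such that
\begin{itemize}
\item[\rm{(i)}] $\|K-H_0\|\to0$;
\item[\rm{(ii)}] for each $K$, there is a smooth homogeneous symplectomorphism $\Phi$ of $X\setminus X_\rho$, equal to the identity outside $\T^n\times D$, with $K\circ\Phi=H_0$;
\item[\rm{(iii)}] the torus $T_\rho$ is invariant under the Reeb flow of $K$, and the flow on it is topologically mixing and has no closed orbits.
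\end{itemize}
\end{Proposition}

\begin{proof}
Let $F$, $S$ and $f$ be given by Proposition \ref{prop:model} for $\nu=(\omega_1,\ldots,\omega_m)$, and set $G=F-\nu\cdot u$. We use the bases from Lemma \ref{lemma:bases}. Note that $\omega=\eps\sum\omega_ia_i$.

{\bf Step 1: Coordinates.} Fix a transcendental number $\lambda$. For a point $P_*\in O$ with $\omega\cdot P_*=1$, and for each small $\ell$, set
\begin{equation}
\label{eq:r}
s=\frac{a_n+\lambda a_{n-1}}{(a_n+\lambda a_{n-1})\cdot P_*},\qquad
r=\frac{\sum_{i\leq m}\omega_i\,a_i\cdot P_*}{(a_n+\lambda a_{n-1})\cdot P_*}.
\end{equation}
The denominator is non-zero by \eqref{eq:bases}, since $c_n+\lambda c_{n-1}\neq0$. We choose $P_*$ so that
\begin{equation}
\label{eq:generic}
r\notin\K(\lambda)\qquad\text{for every }\ell .
\end{equation}
This excludes only countably many hyperplanes. Let $\rho$ be the ray through $P_*$, and let $D\subset O$ be a compact cone containing $\rho$ in its interior.

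Set
$$
e_i=a_i-(a_i\cdot P_*)\,s,\qquad i=1,\ldots,n-1 .
$$
Then $e_1,\ldots,e_{n-1},s$ is a basis of $\R^n$, and $e_i\cdot P_*=0$ and $s\cdot P_*=1$. For $j\leq m$, we have $b_j\cdot s=0$ and $b_j\cdot e_i=\delta_{ij}$. By \eqref{eq:bases}, $s=\omega+O(\eps\ell)$. Thus the leading terms in $e_i$ cancel, and
\begin{equation}
\label{eq:e}
e_i=O(\ell).
\end{equation}
On the half-space $s\cdot p>0$, define
$$
\theta_i(q)=b_i\cdot q,\qquad u_i(p)=\frac{e_i\cdot p}{\ell^2\,s\cdot p}\quad(i\leq m),
\qquad z(p)=\frac{e_{n-1}\cdot p}{\ell^2\,s\cdot p}.
$$
The functions $s\cdot p$, $u$, $z$ are coordinates on this half-space, and $\rho=\{u=0,\,z=0\}$.

Suppose that $u(p)$ and $z(p)$ are $O(1)$. Write $p=(s\cdot p)(P_*+\zeta)$, so that $s\cdot\zeta=0$. Then $a_i\cdot\zeta=e_i\cdot\zeta=O(\ell^2)$ for $i\leq n-1$, and $a_n\cdot\zeta=-\lambda\,a_{n-1}\cdot\zeta$. Hence $\zeta=\sum(a_i\cdot\zeta)\,b_i=O(\ell)$. For small $\ell$, it follows that $p\in D$.

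{\bf Step 2: The Hamiltonian.} Set
$$
K(q,p)=H_0(p)+\eps\,\ell^2\,(s\cdot p)\,G\big(\theta(q),u(p),z(p)\big).
$$
By Step 1, the second term is supported in $\T^n\times D$, and we extend it by zero to $X$. On its support in $\{H_0=1\}$, the function $s\cdot p$ is close to $1$. By \eqref{eq:bases} and \eqref{eq:e}, all derivatives of $\theta$, $u$ and $z$ of positive order are $O(\ell^{-1})$ there. Therefore
$$
\|K-H_0\|\lesssim\eps\,\ell^{2-m}=\ell^3,
$$
which proves (i).

{\bf Step 3: The conjugacy.} For $P\notin\rho$, set
$$
\tilde S(q,P)=\ell^2\,(s\cdot P)\,S\big(\theta(q),u(P),z(P)\big),
$$
again extended by zero, and consider the relations
\begin{equation}
\label{eq:gen}
p=P+\p_q\tilde S,\qquad Q=q+\p_P\tilde S .
\end{equation}
The first one reads $p=P+\ell^2(s\cdot P)\sum_{j\leq m}\p_{\theta_j}S\;b_j$. Equivalently,
$$
s\cdot p=s\cdot P,\qquad z(p)=z(P),\qquad u(p)=u(P)+\p_\theta S .
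$$
By Proposition \ref{prop:model}(ii), the map $(q,P)\mapsto(q,p)$ is a diffeomorphism of $X^\circ\setminus X_\rho$. In particular, the matrix $\mathrm{Id}+\p_q\p_P\tilde S$ is invertible. For fixed $P$, the map $q\mapsto Q$ is thus a local diffeomorphism of $\T^n$ homotopic to the identity, and hence a diffeomorphism.

Consequently, \eqref{eq:gen} defines a symplectomorphism $\Phi\colon(Q,P)\mapsto(q,p)$ of $X^\circ\setminus X_\rho$. It is homogeneous because $\tilde S$ is, and it is the identity outside $\T^n\times D$. By \eqref{eq:bases},
$$
\omega\cdot p=\omega\cdot P+\eps\,\ell^2(s\cdot P)\,\nu\cdot\p_\theta S .
$$
On the other hand, the Hamilton--Jacobi equation gives
$$
G\big(\theta,u(p),z(p)\big)=\nu\cdot u(P)-\nu\cdot u(p)=-\nu\cdot\p_\theta S .
$$
Hence $K(q,p)=\omega\cdot P$, which proves (ii).

{\bf Step 4: The flow on $T_\rho$.} Set $v=\eps\sum_{i\leq m}\omega_ie_i$ and $w=\omega-v$. By Proposition \ref{prop:model}(iii), near a point of $X_\rho$ with $\theta\neq0$,
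$$
K=H_0+\big(f(\theta)-1\big)\,v\cdot p .
$$
Since $v\cdot p=0$ on $\rho$, the Hamilton equations on $X_\rho$ are
\begin{equation}
\label{eq:torus}
\dot p=0,\qquad \dot q=w+f\big(\theta(q)\big)\,v .
\end{equation}
By continuity, this also holds where $\theta=0$. In the basis $a_1,\ldots,a_n$,
\begin{equation}
\label{eq:vw}
\begin{split}
v&=\eps\,(\omega_1,\ldots,\omega_m,\,-\lambda r,\,-r),\\
w&=\eps\,(0,\ldots,0,\,\omega_{n-1}+\lambda r,\,\omega_n+r).
\end{split}
\end{equation}
By \eqref{eq:generic} and the irrationality of $\lambda$, the components of $v$ are linearly independent over $\Q$. So are the last two components of $w$.

Along a trajectory of \eqref{eq:torus}, $\dot\theta=\eps f(\theta)\nu$. If $\theta\neq0$, then $\theta$ moves with positive speed along an irrational line, and the trajectory is not closed. If $\theta=0$, then the trajectory is an irrational line in the two-torus $\ker\theta$. Thus there are no closed orbits.

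Finally, translations by multiples of $w$ preserve $\theta$. Hence the flow of \eqref{eq:torus} is $q\mapsto\psi^t(q)+tw$, where $\psi^t$ is the flow of $f(\theta)v$. It is topologically mixing by Lemma \ref{lemma:stepanoff}, applied with $x=-tw$.
\end{proof}

\section{Mixing pseudo-rotations}
\label{sec:main}

\subsection{Reeb flows}
We can now prove our main result.

\begin{Theorem}
\label{thm:main}
Let $(M,\xi)$ be a prequantization bundle over a closed connected symplectic toric manifold $B$ of dimension $2n-2$, where $n\geq4$. Let $\omega$ be a vector of algebraic type which is positive on the moment cone. Then every $C^{n-2}$-neighborhood of $\alpha_\omega$ contains a contact form $\alpha$ of class $C^{n-2}$, supporting $\xi$, such that
\begin{itemize}
\item[\rm{(i)}] the Reeb flow of $\alpha$ is topologically mixing;
\item[\rm{(ii)}] the closed Reeb orbits of $\alpha$ are exactly those of $\alpha_\omega$, with the same periods and linearized return maps.
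\end{itemize}
In particular, $\alpha$ is non-degenerate and has exactly $\dim\Ho_*(B;\Q)$ simple closed Reeb orbits.
\end{Theorem}

Vectors of algebraic type are dense, so the connection form on $M$ is a $C^{n-2}$-limit of such forms. For $B=\CP^{n-1}$, the manifold $X$ is $\C^n\setminus\{0\}$ and the level $\{H_0=1\}$ is an ellipsoid. Strict convexity is a $C^2$-open condition, and we obtain the following.

\begin{Corollary}
\label{cor:convex}
Let $n\geq4$. Every ellipsoid in $\R^{2n}$ is a $C^{n-2}$-limit of strictly convex hypersurfaces of class $C^{n-2}$ which have exactly $n$ closed characteristics and whose Reeb flows are topologically mixing.
\end{Corollary}

Let us place the theorem among the known results. The ergodic flows of \cite{Ka} are smooth, while ours have finite smoothness. On the other hand, topological mixing rules out $C^0$-rigidity, so our flows lack the feature that is typical of the approximation by conjugation method. They are also not topologically conjugate to the flow of $\alpha_\omega$, although they have the same periodic orbit data and the rotation numbers are algebraic, hence Diophantine.

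Mixing can certainly be achieved by time changes of linear flows on tori, as in \cite{Fa}, but those flows are not Reeb. In our construction such time changes are the dynamics on thin invariant sets. To the best of our knowledge, no topologically mixing Reeb flow with finitely many closed orbits was previously known in any dimension.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a positive homogeneous $C^m$-function $H$ on $X$ \emph{admissible} if it comes with the following data:
\begin{itemize}
\item finitely many disjoint $n$-tori in $X^\circ/\R_+\subset M$, invariant under the Reeb flow of $H$, on each of which the flow is topologically mixing and has no closed orbits; we denote by $Z\subset X^\circ$ the preimage of their union;
\item a finite set $\Lambda$ of rays in $C^\circ$ and a smooth homogeneous symplectomorphism
$$
\Psi\colon X\setminus\bigcup_{\rho\in\Lambda}X_\rho\to X\setminus Z,
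$$
equal to the identity near $X\setminus X^\circ$, such that $H\circ\Psi=H_0$.
\end{itemize}
The function $H_0$ is admissible, with no tori. An admissible function is equal to $H_0$ near $X\setminus X^\circ$, and its closed Reeb orbits are exactly those of $H_0$.

{\bf Step 1: Adding a torus.} We claim that the following holds for any admissible $H$ and any non-empty open sets $U,V\subset M$. There are admissible functions $H''$ with $\|H''-H\|$ arbitrarily small such that $H''=H$ near $Z$, the tori of $H$ are among the tori of $H''$, and one of the tori of $H''$ meets both $U$ and $V$.

We start with an observation. Let $D$ be a compact cone disjoint from $\Lambda$, and let $K$ be a homogeneous $C^m$-function equal to $H_0$ outside $\T^n\times D$. Then $K\circ\Psi^{-1}$ agrees with $H$ near $Z$, and hence extends to $X$. Moreover,
\begin{equation}
\label{eq:transport}
\|K\circ\Psi^{-1}-H\|\leq\mathrm{const}\cdot\|K-H_0\|,
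\end{equation}
where the constant depends only on $\Psi$ and $D$.

View $U$ and $V$ as subsets of $X$ invariant under dilations. Since $Z$ is nowhere dense, the open sets $\Psi^{-1}(U)$ and $\Psi^{-1}(V)$ are non-empty. Apply Proposition \ref{prop:connect} to these sets and to $\Lambda$, and put
$$
H'=H_0\circ\Theta\circ\Psi^{-1},\qquad \Psi'=\Psi\circ\Theta^{-1}.
$$
By \eqref{eq:transport}, we can choose $\Theta$ so that $H'$ is as close to $H$ as we wish. Then $H'$ is admissible, with the same tori, the same set $\Lambda$ and the conjugacy $\Psi'$. Furthermore, there is a non-empty open cone $O$, disjoint from $\Lambda$, such that $\Psi'(X_\rho)$ meets both $U$ and $V$ for every ray $\rho\subset O$.

Next, apply Proposition \ref{prop:insert} to $O$, and put
$$
H''=K\circ(\Psi')^{-1},\qquad \Psi''=\Psi'\circ\Phi,\qquad
\Lambda''=\Lambda\cup\{\rho\},\qquad Z''=Z\cup\Psi'(X_\rho).
$$
By \eqref{eq:transport} for $\Psi'$, we can choose $K$ so that $H''$ is as close to $H'$ as we wish. We have $H''\circ\Psi''=H_0$. The map $\Psi'$ is smooth near $X_\rho$ and conjugates the flow of $K$ to that of $H''$. Hence $H''$ is admissible, and its new torus meets both $U$ and $V$. This proves the claim.

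{\bf Step 2: Absence of short orbits is stable.} Let $H$ be admissible and let $T>0$. We claim that there is $\eta>0$ with the following property. If $\|\tilde H-H\|\leq\eta$ and $\tilde H$ has the same one-jet as $H_0$ along $X\setminus X^\circ$, then every closed Reeb orbit of $\tilde H$ of period at most $T$ is a closed orbit of $H_0$.

Suppose not. Then there are functions $\tilde H_i\to H$ with other closed orbits $x_i$ of period at most $T$. Since $m\geq2$, the Reeb vector fields converge in $C^1$, and they do not vanish. A subsequence of the $x_i$ therefore converges to a closed orbit $x$ of $H$. This orbit is a possibly iterated closed orbit of $H_0$, and it is non-degenerate. By the implicit function theorem, for large $i$ the function $\tilde H_i$ has only one closed orbit near $x$ with period close to that of $x$. But $x$ itself is such an orbit. This is a contradiction.

{\bf Step 3: The limit.} Let $(U_j,V_j)$, $j\geq1$, enumerate all pairs of non-empty sets from a countable base of the topology of $M$. Starting with $H_0$, use Step 1 to construct admissible functions $H_j$ with the following properties:
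\begin{itemize}
\item one of the tori of $H_j$, call it $T_j$, meets both $U_j$ and $V_j$;
\item $H_{j+1}=H_j$ near the tori of $H_j$, and these are also tori of $H_{j+1}$;
\item $\sum_{i\geq j}\|H_{i+1}-H_i\|\leq\eta_j$ for all $j\geq0$.
\end{itemize}
Here $\eta_0>0$ is any small number, and $\eta_j$ for $j\geq1$ is given by Step 2 for $H_j$ and $T=j$. The last requirement can be met because $\eta_j$ is known before $H_{j+1}$ is chosen.

The sequence $H_j$ converges in $C^m$ to a positive homogeneous function $H$ with $\|H-H_0\|\leq\eta_0$. Let $\alpha$ be the corresponding contact form. The function $H$ has the same $m$-jet as $H_0$ along $X\setminus X^\circ$. Together with Step 2, this proves (ii).

Similarly, $H$ has the same $m$-jet as $H_j$ along the preimage of $T_j$. Hence $T_j$ is invariant under the Reeb flow $\varphi^t$ of $\alpha$, and the flow on it is topologically mixing. Given non-empty open sets $U,V\subset M$, choose $j$ with $U_j\subset U$ and $V_j\subset V$. Then
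$$
\varphi^t(U\cap T_j)\cap(V\cap T_j)\neq\emptyset
$$
for all large $t$. This proves (i).
\end{proof}

\subsection{Hamiltonian diffeomorphisms}
The construction also works in the discrete-time setting, where the mixing question has mainly been studied.

\begin{Theorem}
\label{thm:ham}
Let $B$ be a closed connected symplectic toric manifold of dimension $2n-2$, where $n\geq4$, with moment map $\mu$. Let $\omega=(\omega',1)\in\R^{n-1}\times\R$ be of algebraic type. Then there exist one-periodic in time Hamiltonians of class $C^{n-2}$, arbitrarily $C^{n-2}$-close to $\omega'\cdot\mu$, whose time-one maps are topologically mixing and have exactly $\dim\Ho_*(B;\Q)$ periodic points. These are the fixed points of the torus action, and they are non-degenerate for all iterates.
\end{Theorem}

Ginzburg and G\"urel \cite{GG} proved that a pseudo-rotation of a complex projective space is $C^0$-rigid if its mean index vector is exponentially Liouville. For $B=\CP^{n-1}$, Theorem \ref{thm:ham} shows that in finite smoothness this conclusion can fail without an arithmetic hypothesis.

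\begin{proof}
We pass to the suspension. Let $X=B\times T^*S^1$ and $M=B\times S^1$, with time $t=q_n$ and moment map $p=(\mu,p_n)$. Now $C^\circ$ is the product of the interior of the moment polytope with $\R$. Let $\tau=(0,\ldots,0,1)$. We make the following substitutions in Section \ref{sec:pert} and in the proof of Theorem \ref{thm:main}.
\begin{itemize}
\item Dilations are replaced by translations in $p_n$, and rays by lines parallel to $\tau$.
\item Homogeneous Hamiltonians $H$ are replaced by functions $p_n+\bar H$, where $\bar H$ is a function on $M$. The Reeb flow is replaced by the induced flow on $M$, which is the suspension of the time-one map of $\bar H$.
\item Homogeneous maps are replaced by maps which preserve $t$ and commute with translations in $p_n$.
\item The open sets $U$ and $V$ are taken in the slice $\{t=0\}$, and topological mixing refers to the first return map to this slice.
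\end{itemize}
With these substitutions, the proof of Theorem \ref{thm:main} applies verbatim. It remains to check the two propositions.

In Proposition \ref{prop:connect}, take $\chi$ to be independent of $p_n$ and equal to $1$ near the segment. Then $\Theta$ and $H_0\circ\Theta$ have the required form. The sets $A_i$ are now open in $\T^{n-1}\times\{0\}$. Since $\omega\cdot e=0$, the vector $e$ is not parallel to $\tau$, so the points $q_i\in A_i$ still exist. The rest of the proof is unchanged.

In Proposition \ref{prop:insert}, choose any $P_*\in O$, and replace $P_*$ by $\tau$ in the definitions of $s$, $r$ and $e_i$. Set
$$
u_i=\ell^{-2}\,e_i\cdot(p-P_*),\qquad z=\ell^{-2}\,e_{n-1}\cdot(p-P_*),
$$
and drop the factors $s\cdot p$ and $s\cdot P$ from $K$ and $\tilde S$. Since $e_i\cdot\tau=0$, the functions $K-H_0$ and $\tilde S$ do not depend on the last momentum coordinate. Since $\omega\cdot\tau=1$, the estimates of Steps 1 and 2 are unchanged. (To bound the support, translate $p$ along $\tau$ so that $s\cdot(p-P_*)=0$.) Step 3 and equations \eqref{eq:torus} and \eqref{eq:vw} are also unchanged. However, now $v\cdot\tau=0$, and we need a substitute for \eqref{eq:generic}.

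Write $\tau_i=a_i\cdot\tau$. These integers are non-zero for small $\ell$, and
$$
r=\frac{\sum_{i\leq m}\omega_i\tau_i}{\tau_n+\lambda\tau_{n-1}}
$$
has a non-zero algebraic numerator. Let $k\in\Z^n$ and $k_i=a_i\cdot k$. Suppose that $k\cdot v=0$ or $k\cdot w=0$. By \eqref{eq:vw}, the number $r(k_n+\lambda k_{n-1})$ is algebraic. As $\lambda$ is transcendental, $(k_{n-1},k_n)=x(\tau_{n-1},\tau_n)$ for some $x\in\Q$.
\begin{itemize}
\item If $k\cdot v=0$, then $\sum_{i\leq m}(k_i-x\tau_i)\,\omega_i=0$, and hence $k=x\tau$. Thus $v$ generates a dense subgroup of the torus $\{t=0\}$.
\item If $k\cdot w=0$, then $x\sum_{i\leq n}\omega_i\tau_i=0$, and hence $k_{n-1}=k_n=0$. Thus $w$ generates a dense subgroup of $\ker\theta$.
\end{itemize}
As before, it follows that $T_\rho$ contains no closed orbits. The $j$th iterate of the return map on $T_\rho\cap\{t=0\}$ is $q\mapsto\psi^j(q)+jw$. It is topologically mixing by Lemma \ref{lemma:stepanoff}, applied to the torus $\{t=0\}$.
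\end{proof}

\begin{Remark}
The loss of smoothness is built into the method. In Proposition \ref{prop:model}, the function $1/f$ must be integrable on $\T^m$, which forces $\gamma<m$. In Section \ref{sec:pert}, the smallness of the perturbations comes from rational approximations of a fixed Diophantine vector, and these are only polynomially good. We do not know whether Theorems \ref{thm:main} and \ref{thm:ham} hold in class $C^\infty$ for some other frequencies. The mixing tori have measure zero, so our argument gives no information on mixing with respect to the volume.
\end{Remark}

\end{document}
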